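# Exponentially many finite multiple zeta values are linearly independent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the finite multiple zeta values of weight at most $w$ span a $\mathbb Q$-vector space of dimension $\gg 2^{w/3}/w$. Zagier's conjecture predicts the growth rate $1.3247\ldots$, and $2^{1/3}=1.2599\ldots$. We also prove that the first $s$ finite polylogarithms at any rational point other than $0,1$ span a space of dimension $\gg\sqrt{s/\log s}$. Both results hold on every set of primes of positive upper density. In particular, there are infinitely many odd $k$ such that $p\nmid B_{p-k}$ for a set of primes $p$ of positive upper density.

## 1. Introduction

For an infinite set $\mathcal S$ of primes, consider the $\mathbb Q$-algebra
$$\mathcal A_{\mathcal S}=\prod_{p\in\mathcal S}\mathbb F_p\Big/\bigoplus_{p\in\mathcal S}\mathbb F_p .$$
We write $\mathcal A$ when $\mathcal S$ is the set of all primes; it projects onto every $\mathcal A_{\mathcal S}$. Put $\theta_{\mathcal S}(X)=\sum_{p\in\mathcal S,\,p\le X}\log p$. The *upper density* of $\mathcal S$ is $\limsup\theta_{\mathcal S}(X)/X$.

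An *index* is a tuple $u=(u_1,\dots,u_r)$ of positive integers. Its *weight* is $u_1+\dots+u_r$ and its *depth* is $r$. Put
$$H_n(u)=\sum_{0<n_1<\dots<n_r\le n}\frac1{n_1^{u_1}\cdots n_r^{u_r}},\qquad H_n(\varnothing)=1 .$$
The finite multiple zeta values, finite polylogarithms and finite zeta values are the following elements of $\mathcal A$, where $B_n$ is the Bernoulli number:
$$\zeta_{\mathcal A}(u)=\big(H_{p-1}(u)\big)_p,\qquad \mathcal L_k(z)=\Big(\sum_{n=1}^{p-1}\frac{z^n}{n^k}\Big)_p,\qquad Z(k)=\Big(\frac{B_{p-k}}k\Big)_p .$$
Let $\mathcal Z_w$ be the $\mathbb Q$-span of the $\zeta_{\mathcal A}(u)$ of weight $w$. Zagier's dimension conjecture [KZ] states that
$$\sum_w(\dim\mathcal Z_w)\,t^w=\frac{1-t^2}{1-t^2-t^3}.$$
The predicted dimensions grow like $(1.3247\ldots)^w$. They are upper bounds by work of Akagi–Hirose–Yasuda and Jarossay (see [KZ], [J]).

Lower bounds are the difficulty, and they are what arithmetic applications need. Sakugawa and Seki [SS1] computed the mod $p$ étale polylogarithm, locally at $p$, in terms of the finite polylogarithm. Their application to Galois cohomology needs a finite polylogarithm to be non-zero, and for this they assume that $p$ is regular.

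### Previous results

Until recently, no finite multiple zeta value of positive weight was known to be non-zero; see [KZ], [S]. Matsusaka [M] proved that one of $Z(3)$ and $Z(5)$ is non-zero, and deduced that infinitely many $\zeta_{\mathcal A}(u)$ are non-zero. The preprint [W] announces that there are infinitely many non-Wolstenholme and non-Wieferich primes, that is, $Z(3)\ne0$ and $\mathcal L_1(-1)\ne0$. (We know only this announced statement, and we do not use it.)

To our knowledge, it was not known that the finite multiple zeta values span a space of infinite dimension, or that $Z(k)\neq0$ for infinitely many $k$.

### New results

Below, $c$ denotes an absolute positive constant, and $\mathcal S$ is any set of primes of upper density $\delta>0$.

**Theorem 1.** *For every $w\ge1$, the image of $\mathcal Z_0+\dots+\mathcal Z_w$ in $\mathcal A_{\mathcal S}$ has dimension at least $c\,\delta\,2^{w/3}/w$. In particular,*
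$$\dim_{\mathbb Q}(\mathcal Z_0+\dots+\mathcal Z_w)\ \ge\ c\,\frac{2^{w/3}}{w}.$$

**Corollary 2.** *There is an integer $g\ge1$ such that $\dim\mathcal Z_w\gg 2^{w/3}/w^2$ for all large multiples $w$ of $g$.*

For $z=z_1/z_2$ in lowest terms, put $\operatorname{ht}z=|z_1|+|z_2|$.

**Theorem 3.** *Let $z\in\mathbb Q\setminus\{0,1\}$ and $s\ge3$. The $\mathbb Q$-span of $1,\mathcal L_1(z),\dots,\mathcal L_s(z)$ in $\mathcal A_{\mathcal S}$ has dimension at least*
$$c\,\sqrt{\frac{\delta s}{\log(s\operatorname{ht}z)}} .$$

**Corollary 4.** *Let $s\ge3$, and let $k$ run over the odd integers in $[3,s]$.*

1. *The span of $1$ and the $Z(k)$ in $\mathcal A_{\mathcal S}$ has dimension at least $c\sqrt{\delta s/\log s}$.*
2. *The primes $p$ dividing all the $B_{p-k}$ have upper density $O((\log s)/s)$.*
3. *For at least $c\sqrt{s/\log s}-1$ values of $k$, the set of primes with $p\nmid B_{p-k}$ has positive upper density. For each such $k$ and all large $p$ in that set, the restriction map*
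$$H^1(\mathbb Z[1/p],\mathbb Z_p(k))\longrightarrow H^1(\mathbb Q_p,\mathbb Z_p(k))$$
*is an isomorphism.*

Part 1 is the finite analogue of the Ball–Rivoal theorem [BR], with the order of growth that Fischler [F] obtained for real zeta values. We know of no analogue of Theorem 1 for real multiple zeta values. We do not prove the exact dimension conjecture, nor the non-vanishing of any prescribed value.

### Method

We use an idea of Matsusaka [M]. A Gram matrix of functions on $\mathbb F_p$ has rank at most $p$, and this forces a rational determinant to be divisible by many primes. We also follow him in using the binomial basis. He assumes that all the finite values involved vanish, and certifies that his determinant is non-zero by a computation modulo $17$.

We instead write the Gram matrix in a basis of the unknown space of finite values, and stack the resulting rational matrices. The main step is a zero estimate for the stacked matrix, valid whatever relations the finite values satisfy. It is a difference analogue of Shidlovsky's lemma. The only analytic input is the prime number theorem.

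## 2. A criterion for linear independence

A *tree* is a finite set $I$ of indices that contains $\varnothing$ and is closed under deleting the last entry. We write $(u,k)$ for $u$ followed by the entry $k$.

A *system* on $I$ with multiplier $\lambda\in\mathbb Q^\times$ consists, for every large prime $p$, of functions $f_u:\{0,\dots,p-1\}\to\mathbb F_p$ $(u\in I)$ such that $f_\varnothing=1$ and
$$f_{(u,k)}(n)=\lambda f_{(u,k)}(n-1)+n^{-k}f_u(n-1)\qquad(1\le n<p),\tag{1}$$
$$f_{(k)}(0)=\lambda f_{(k)}(p-1).\tag{2}$$
Condition (2) concerns only indices of depth one.

Let $(f_u)_{u\in I}$ and $(g_v)_{v\in J}$ be systems with multipliers $\lambda$ and $\mu$. Their *moments* are
$$\Lambda_{u,v}(P)=\Big(\sum_{n=0}^{p-1}P(n)f_u(n)g_v(n)\Big)_p\in\mathcal A\qquad(P\in\mathbb Q[x]).$$
For $P=\sum c_l\binom xl$ put $\|P\|=\sum|c_l|$. Recall that $P$ is integer-valued exactly when all the $c_l$ are integers.

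Let $\Omega$ be a finite family of elements $\omega=(\omega_p)_p$ of $\mathcal A$, containing $1$, with fixed representatives. Let $h\ge0$. We say that the moments have *height at most $h$ over $\Omega$* if, for every large $L$, there is an integer $d_L\geq 1$ with the following property. For all $u,v$ and every integer-valued $P$ of degree less than $L$, there are integers $c_\omega$ such that $|c_\omega|\le e^{hL+o(L)}\|P\|$ and
$$d_L\sum_{n=0}^{p-1}P(n)f_u(n)g_v(n)=\sum_{\omega\in\Omega}c_\omega\,\omega_p\quad\text{in }\mathbb F_p,\ \text{ for every prime }p>L+1.\tag{3}$$
The $c_\omega$ do not depend on $p$, and the $o(L)$ does not depend on $P$.

For a non-empty index $u$, put $u^+=(u_1+1,u_2,\dots,u_r)$.

**Proposition 5.** *Suppose that the moments have height at most $h$ over $\Omega$. Let $r\ge1$ be the largest depth in $I$. Let $U\subset I$ be a non-empty set of indices of depth $r$ such that $u^+\notin I$ for all $u\in U$. Let $D$ be the dimension of the span of $\Omega$ in $\mathcal A_{\mathcal S}$, and put $a=D|I|$ and $b=|J|$. Then*
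$$\delta|U|^2\le4(h+2)\,a\,(1+a/b).\tag{4}$$
*In particular, if $|I|\le3|U|$, then*
$$D\ge\min\left\{\frac{\delta|U|}{24(h+2)},\ \sqrt{\frac{\delta|J|}{72(h+2)}}\right\}.\tag{5}$$

Sections 3 and 4 prove this. Let $V$ be the span of $\Omega$ in $\mathcal A_{\mathcal S}$. By (3), it contains the images of all the moments. Fix a basis $e_0=1,e_1,\dots,e_{D-1}$ of $V$, and let $\alpha_0,\dots,\alpha_{D-1}:V\to\mathbb Q$ be the dual basis.

## 3. The zero estimate

### 3.1. Triangular difference systems

Call a square matrix $M(x)$ *admissible* if it is upper triangular, its diagonal entries lie in $\mathbb Q^\times$, and its other entries lie in $x^{-1}\mathbb Q[x^{-1}]$. Its inverse is then admissible too. The *coefficients* of $M$ are the constant matrices $M_k$ in $M=\sum M_kx^{-k}$.

**Lemma 6.** *Let $M$ be admissible of size $n$, and put $\tau y=y(x-1)M(x)$ for row vectors $y\in\mathbb Q(x)^n$. Let $N$ be a $\tau$-stable $\mathbb Q(x)$-subspace. Then $N$ is spanned by $W=N\cap\mathbb Q^n$, and $W$ is stable under right multiplication by the coefficients of $M$ and of $M^{-1}$.*

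*Proof.* We prove the first assertion by induction on $n$, and may assume $N\ne0$. Take the largest $i$ such that $N$ contains a non-zero vector whose first $i-1$ coordinates vanish. These vectors span a $\tau$-stable line. It has a generator $y$ with $y_i=1$, and then $\tau y=M_{ii}y$.

We claim that $y$ is constant. Let $j>i$, and suppose that $y_l\in\mathbb Q$ for all $l<j$. Then
$$M_{ii}\,y_j(x)-M_{jj}\,y_j(x-1)=\sum_{l<j}y_lM_{lj}\in x^{-1}\mathbb Q[x^{-1}].$$
Suppose that $y_j$ has a pole in some coset of $\mathbb Z$ in $\mathbb C$, and let $\beta,\beta'$ be its first and last poles in that coset. The left side then has the two distinct poles $\beta$ and $\beta'+1$, which is impossible. So $y_j$ is a polynomial, and both sides vanish. The roots of $y_j$ are then stable under translation by $1$, so $y_j$ is constant. This proves the claim.

Thus $yM=M_{ii}y$, and $M$ acts on the quotient by $y$. In the basis given by the standard vectors other than the $i$-th, its entries are $M_{jl}-M_{ji}y_l$. This matrix is admissible. By induction, $N/\mathbb Q(x)y$ is spanned by constant vectors, and hence so is $N$.

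For $\xi\in W$ we have $\xi M=\tau\xi\in N$. So $NM\subset N$, and by dimension $NM=N=NM^{-1}$. As $N=W\otimes\mathbb Q(x)$, the coefficients of $\xi M$ and $\xi M^{-1}$ lie in $W$. ∎

### 3.2. The difference equation of the moments

Regard $f(n)=(f_u(n))$ as a column and $g(n)=(g_v(n))$ as a row. Then (1) reads
$$f(n)=A(n)f(n-1),\qquad g(n)=g(n-1)B(n).$$
The diagonal entries of $A(x)$ and $B(x)$ are $1$ at $\varnothing$, and $\lambda$ and $\mu$ respectively elsewhere. Their other non-zero entries are $A_{(u,k),u}=x^{-k}$ and $B_{v,(v,k)}=x^{-k}$.

Put $Y_n=f(n)g(n)$ and $F_p(x)=\sum_{n=0}^{p-1}Y_n/(x-n)$. Over $\mathbb F_p$, the matrix $C_p(x)=F_p(x)-A(x)F_p(x-1)B(x)$ equals
$$\frac{Y_0-A(x)Y_{p-1}B(x)}x+\sum_{n=1}^{p-1}\frac{A(n)Y_{n-1}B(n)-A(x)Y_{n-1}B(x)}{x-n}.$$
We have
$$\frac{n^{-k}-x^{-k}}{x-n}=\sum_{i=1}^k n^{i-k-1}x^{-i}.$$
So $C_p$ is a polynomial in $x^{-1}$ without constant term, of degree bounded independently of $p$.

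Its $(\varnothing,\varnothing)$ entry is $0$. By (2), its $((j),\varnothing)$ entry is, for large $p$,
$$-x^{-j-1}+\sum_{i=1}^jx^{-i}\sum_{n=1}^{p-1}n^{i-j-1}=-x^{-j-1}.$$

Now expand in powers of $x^{-1}$ and pass to $\mathcal A_{\mathcal S}$ coefficient by coefficient. The $F_p$ give the series $\sum_l\Lambda_{u,v}(x^l)x^{-l-1}$, with coefficients in $V$. Hence the $C_p$ also give coefficients in $V$, and we may apply the $\alpha_i$. Define an $a\times b$ matrix over $\mathbb Q[[x^{-1}]]$ by
$$\mathbf F_{(i,u),v}(x)=\sum_{l\ge0}\alpha_i\big(\Lambda_{u,v}(x^l)\big)\,x^{-l-1}\qquad(0\le i<D,\ u\in I,\ v\in J).$$
With $\mathbf A=\operatorname{diag}(A,\dots,A)$, we obtain
$$\mathbf F(x)=\mathbf A(x)\mathbf F(x-1)B(x)+\mathbf C(x),\tag{6}$$
where $\mathbf C$ has entries in $x^{-1}\mathbb Q[x^{-1}]$ and
$$\mathbf C_{(i,\varnothing),\varnothing}=0,\qquad \mathbf C_{(i,(j)),\varnothing}=\begin{cases}-x^{-j-1}&(i=0),\\0&(i>0).\end{cases}\tag{7}$$

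### 3.3. The estimate

**Proposition 7.** *There is a constant $C_0\geq 0$ with the following property for all $m,m'\ge1$. Let $P=(P_{i,u})\in\mathbb Q[x]^a$ and $Q\in\mathbb Q[x]^b$ be row vectors with*
$$\deg P<m,\qquad P\mathbf F+Q=O(x^{-m'}).$$
*If $P_{0,u}\ne0$ for some $u\in U$, then $bm'\le am+C_0$.*

*Proof.* Consider
$$M=\begin{pmatrix}\mathbf A^{-1}&-\mathbf A^{-1}\mathbf C\\0&B\end{pmatrix},\qquad M^{-1}=\begin{pmatrix}\mathbf A&\mathbf CB^{-1}\\0&B^{-1}\end{pmatrix}.$$
These are admissible if we order the first block by decreasing depth and the second by increasing depth. Define $\tau$ as in Lemma 6, and put
$$(P^{(j)},Q^{(j)})=\tau^j(P,Q),\qquad R^{(j)}=P^{(j)}\mathbf F+Q^{(j)} .$$
By (6), $R^{(j+1)}(x)=R^{(j)}(x-1)B(x)$. Since $\mathbf A^{-1}$ and $B$ are bounded at infinity,
$$P^{(j)}=O(x^m),\qquad R^{(j)}=O(x^{-m'}).\tag{8}$$
Let $N$ be the $\mathbb Q(x)$-span of the $\tau^j(P,Q)$ for $j\ge0$, and let $W$ be as in Lemma 6.

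*Step 1. $W$ contains a vector $(0,\eta)$ with $\eta_\varnothing\ne0$.*

Take $u=(u_1,\dots,u_r)\in U$ with $P_{0,u}\neq0$. Since $W$ spans $N$, some $\xi\in W$ has $\xi_{0,u}\ne0$.

For $k\geq 1$, let $E_k$ be the coefficient of $x^{-k}$ in $M^{-1}$. On the first block it acts by
$$(\xi E_k)_{i,t}=\xi_{i,(t,k)},$$
where coordinates with index outside $I$ are read as zero. The $\varnothing$-column of $B$ is a standard basis vector, so the same is true of $B^{-1}$. Hence the $\varnothing$-coordinate in the second block of $\xi E_k$ is
$$\sum_{i,t}\xi_{i,t}\cdot[x^{-k}]\,\mathbf C_{(i,t),\varnothing}.$$

Put $\xi'=\xi E_{u_r}\cdots E_{u_2}$, with $\xi'=\xi$ if $r=1$. Then $\xi'_{i,t}=\xi_{i,(t,u_2,\dots,u_r)}$, which vanishes when $t$ has depth at least two.

Now consider $\xi'E_{u_1+1}\in W$. Its first block has coordinates $\xi_{i,(t,u^+)}$. These all vanish, because $u^+\notin I$ and $I$ has no index of depth greater than $r$. By (7), the $\varnothing$-coordinate of its second block is $-\xi'_{0,(u_1)}=-\xi_{0,u}\ne0$.

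*Step 2. $W$ contains $0\oplus\mathbb Q^b$.*

Let $\epsilon_v$ $(v\in J)$ be the standard basis of $0\oplus\mathbb Q^b$. For $k\ge1$, the coefficient of $x^{-k}$ in $M$ sends $\epsilon_v$ to $\epsilon_{(v,k)}$, or to zero if $(v,k)\notin J$.

Given $v=(v_1,\dots,v_l)\in J$, apply these maps for $k=v_1,\dots,v_l$ to $(0,\eta)$. The result is $\eta_\varnothing\epsilon_v$ plus a combination of basis vectors of greater depth. Descending induction on the depth gives $\epsilon_v\in W$.

*Step 3. A determinant.*

Let $e=\dim N\le a+b$. The vectors $\tau^j(P,Q)$ with $0\le j<e$ form a basis of $N$. Write them as the rows of a matrix $(\mathbf P\mid\mathbf Q)$.

By Step 2, $\mathbf P$ has rank $e-b$. Let $\mathbf P'$ consist of $e-b$ of its columns that span its column space. Then
$$\Phi=\det(\mathbf P'\mid\mathbf Q)$$
is a non-zero rational function. The columns of $\mathbf P\mathbf F$ are combinations of those of $\mathbf P'$ over $\mathbb Q((x^{-1}))$. By (8),
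$$\Phi=\det(\mathbf P'\mid\mathbf P\mathbf F+\mathbf Q)=O(x^{am-bm'}).$$

Choose $\kappa$ such that $x^\kappa M$ has polynomial entries, and put $q(x)=\prod_{j=0}^{a+b-1}(x-j)^\kappa$. Since $\tau^jy=y(x-j)M(x-j+1)\cdots M(x)$, the polynomial $q$ clears the denominators of $(\mathbf P\mid\mathbf Q)$. So $q^e\Phi$ is a non-zero polynomial. Its degree is non-negative, which gives $am-bm'+\kappa(a+b)^2\ge0$. ∎

## 4. Proof of Proposition 5

Let $X\to\infty$ along a sequence on which $\theta_{\mathcal S}(X)/X\to\delta$. All the data of Section 2 stay fixed. Put
$$m=\Big\lceil\frac{2X}{|U|}\Big\rceil,\qquad m'=\Big\lfloor\frac{am+C_0}b\Big\rfloor+1,\qquad L=m+m'.$$
For $0\le i<D$, let $K_i$ be the rational matrix with entries
$$(K_i)_{(u,s),(v,t)}=\alpha_i\left(\Lambda_{u,v}\Big(\tbinom xs\tbinom xt\Big)\right),$$
where $u\in I$, $0\le s<m$, $v\in J$ and $0\le t<m'$. Stack $K_0,\dots,K_{D-1}$ vertically to get a matrix $K$ with $am$ rows. Let $\rho$ be its rank. Let $\rho'$ be the rank of the stack of $K_1,\dots,K_{D-1}$, with $\rho'=0$ if $D=1$.

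**The rank over $\mathbb Q$.** Take a linear relation among the rows of $K$, with coefficients $c_{i,u,s}$, and put $P_{i,u}=\sum_sc_{i,u,s}\binom xs$. For $l\geq 0$, the coefficient of $x^{-l-1}$ in $(P\mathbf F)_v$ is
$$\sum_{i,u}\alpha_i\big(\Lambda_{u,v}(x^lP_{i,u})\big).$$
This vanishes for $l<m'$. So $P\mathbf F+Q=O(x^{-m'})$, where $-Q$ is the polynomial part of $P\mathbf F$.

Since $bm'>am+C_0$, Proposition 7 gives $P_{0,u}=0$ for all $u\in U$. The rows of $K_0$ with $u\in U$ are therefore independent modulo all the other rows. Hence
$$\rho\ge\rho'+|U|m\ge\rho'+2X.\tag{9}$$

**The size of the entries.** We have
$$\sum_{s,t}\tbinom xs\tbinom xt\,y_1^sy_2^t=\sum_l\tbinom xl(y_1+y_2+y_1y_2)^l .$$
The powers of $y_1+y_2+y_1y_2$ have non-negative coefficients. Taking $y_1=y_2=e^{-1}$ gives
$$\big\|\tbinom xs\tbinom xt\big\|\le e^{s+t}\sum_l(2e^{-1}+e^{-2})^l\le8e^L.$$
Let $d$ be a common denominator of the finitely many numbers $\alpha_i(\omega)$. By (3), the matrix $\widetilde K=d\,d_LK$ has integer entries of absolute value at most $e^{(h+1)L+o(L)}$. Denote its blocks by $\widetilde K_i$.

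**The rank modulo $p$.** Fix representatives $(e_{i,p})_p$ of the $e_i$, with $e_{0,p}=1$. The relations $\omega_p=\sum_i\alpha_i(\omega)e_{i,p}$ hold for all $p\in\mathcal S$ beyond a bound independent of $L$. So, for large $L$ and every $p\in\mathcal S$ with $p>L+1$, equation (3) gives, in $\mathbb F_p$,
$$\Big(\widetilde K_0+\sum_{i\ge1}e_{i,p}\widetilde K_i\Big)_{(u,s),(v,t)}=d\,d_L\sum_{n=0}^{p-1}\tbinom nsf_u(n)\cdot\tbinom ntg_v(n).$$
The matrix on the right is a sum of $p$ matrices of rank at most one. The stack of the $\widetilde K_i$ with $i\ge1$ has rank at most $\rho'$ modulo $p$. Therefore
$$\operatorname{rank}_{\mathbb F_p}\widetilde K\le\rho'+p.\tag{10}$$

**Comparison.** Let $\Delta$ be a non-zero $\rho\times\rho$ minor of $\widetilde K$. If a square integer matrix has corank $j$ modulo $p$, then $p^j$ divides its determinant. By (9) and (10), $v_p(\Delta)\ge X$ for all $p\in\mathcal S$ with $L+1<p\le X$. With the prime number theorem and $\rho\le am$, this gives
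$$X\big(\theta_{\mathcal S}(X)-L-o(L)\big)\le\log|\Delta|\le\log\big((am)!\big)+am\big((h+1)L+o(L)\big).$$
Here $X=|U|m/2+O(1)$ and $L=(1+a/b)m+O(1)$. Divide by $m^2$ and pass to the limit:
$$\frac{\delta|U|^2}4\le\Big(\frac{|U|}2+a(h+1)\Big)\Big(1+\frac ab\Big).$$
Since $|U|\le a$, this proves (4).

By (4), one of $a$ and $a^2/b$ is at least $\delta|U|^2/(8(h+2))$. When $a\le3D|U|$, this gives (5). ∎

## 5. Finite multiple zeta values

### 5.1. Three operators

We use the following operators on $\mathbb Q[x]$.

- *Summation* sends $P$ to the polynomial $Q$ with $Q(x+1)-Q(x)=P(x)$ and $Q(0)=0$. It sends $\binom xl$ to $\binom x{l+1}$, so it preserves norms and integer-valuedness.
- *Translation* sends $P(x)$ to $P(x+1)$. It preserves integer-valuedness and at most doubles the norm.
- *Division* is $\partial P=(P(x)-P(0))/x$.

For division we have
$$P=\sum_{i<k}(\partial^iP)(0)\,x^i+x^k\partial^kP,\qquad \partial\tbinom xl=\frac1l\sum_{i=0}^{l-1}(-1)^{l-1-i}\tbinom xi\quad(l\ge1).\tag{11}$$
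In particular $\|\partial P\|\le\|P\|$. Also $|P(0)|\le\|P\|$.

Put $\ell_L=\operatorname{lcm}(1,\dots,L)=e^{L+o(L)}$. If $P$ is integer-valued of degree at most $L$, then $\ell_L\partial P$ is integer-valued.

### 5.2. Proof of Theorem 1

On any tree, the functions $n\mapsto H_n(u)$ form a system with multiplier $1$. Indeed, (1) is immediate, and (2) holds because $H_{p-1}(k)\equiv0\pmod p$ for $p>k+1$. We use these functions on both $I$ and $J$.

**Lemma 8.** *Suppose that the weights of any $u\in I$ and $v\in J$ add up to at most $w$. Then the moments have height at most $w$ over the family of all $\zeta_{\mathcal A}(t)$ of weight at most $w$.*

*Proof.* By the stuffle product, $H_n(u)H_n(v)$ is a fixed integer combination of sums $H_n(t)$ of weight at most $w$. So it suffices to treat $\sum_{n=0}^{p-1}P(n)H_n(t)$.

Let $p>L+1$, and let $P$ have degree less than $L$ and $p$-integral coefficients. If $t=\varnothing$, the sum vanishes modulo $p$. If $t=(t',k)$, let $Q$ be the summation of $P$ and put $R=\partial^kQ$. Interchange the two outer sums, and use $Q(p)\equiv0$ and (11). In $\mathbb F_p$ this gives
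$$\begin{aligned}\sum_{n=0}^{p-1}P(n)H_n(t',k)&=-\sum_{n=1}^{p-1}\frac{Q(n)}{n^k}H_{n-1}(t')\\&=-\sum_{i=1}^{k-1}(\partial^iQ)(0)\,H_{p-1}(t',k-i)+R(0)H_{p-1}(t')-\sum_{n=0}^{p-1}R(n+1)H_n(t').\end{aligned}$$
The polynomial $R$ has $p$-integral coefficients and $\deg R\le\deg P$, so we may iterate.

The result is a combination of finite multiple zeta values of weight at most $w$, with rational coefficients independent of $p$. These coefficients have absolute value $O_w(\|P\|)$. Each term uses $\partial$ at most $w$ times, always on polynomials of degree at most $L$. So $d_L=\ell_L^w$ clears the denominators when $P$ is integer-valued. ∎

The dimension in Theorem 1 is always at least $1$, so we may assume that $w$ is large. Put
$$k=\Big\lfloor\frac w6+\frac{\log_2w}4\Big\rfloor,\qquad\text{so that}\quad 4^k\asymp2^{w/3}w^{1/2}.$$
Let $U$ be the set of indices of weight $2k+1$ and depth $k+1$. Let $I$ be the tree of their initial segments. For $u\in U$, the index $u^+$ has weight $2k+2$, so $u^+\notin I$. We have
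$$|U|=\binom{2k}k\asymp2^{w/3}.$$
An initial segment of depth $j\le k$ has weight at most $k+j$. Hence
$$|I|-|U|\le\sum_{j=0}^k\binom{k+j}j=\binom{2k+1}k\le2|U|.$$

Let $J$ be the tree of all indices of weight at most $w-2k-1$. Then $|J|=2^{w-2k-1}\asymp2^{2w/3}w^{-1/2}$. Lemma 8 and (5) give
$$D\gg\min\left\{\frac{\delta\,2^{w/3}}w,\ \frac{\delta^{1/2}\,2^{w/3}}{w^{3/4}}\right\}=\frac{\delta\,2^{w/3}}w,$$
with an absolute implied constant. ∎

### 5.3. Proof of Corollary 2

Call a finite non-empty family of non-empty indices *good* if the set of primes at which all the corresponding $H_{p-1}(u)$ are non-zero modulo $p$ has positive upper density.

Good families exist. Otherwise, for each $w$, all the values of weight between $1$ and $w$ would vanish on a set of density one. This contradicts Theorem 1 for large $w$.

Choose a good family for which the greatest common divisor $g$ of the weights is minimal, and let $\mathcal S$ be its set of primes. By minimality, a value whose weight is not divisible by $g$ vanishes on $\mathcal S$ outside a set of density zero. Choose $w_0$ such that every multiple of $g$ that is at least $w_0$ is a sum of weights from the family, with repetitions allowed.

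Let $w$ be a large multiple of $g$. Remove a set of density zero from $\mathcal S$ to obtain a set $\mathcal S'$ on which every value of weight at most $w$ and not divisible by $g$ vanishes. The upper density is unchanged.

By Theorem 1, there is a multiple $j\le w-w_0$ of $g$ such that the image of $\mathcal Z_j$ in $\mathcal A_{\mathcal S'}$ has dimension $\gg2^{w/3}/w^2$. Take a product of values from the family with total weight $w-j$. It is a unit in $\mathcal A_{\mathcal S'}$, and by the stuffle product it multiplies $\mathcal Z_j$ into $\mathcal Z_w$. So $\dim\mathcal Z_w\gg2^{w/3}/w^2$. ∎

## 6. Finite polylogarithms

To keep multiple polylogarithms out of the moments, we use periodic solutions of (1) with reciprocal multipliers.

### 6.1. The two systems

Fix $z=z_1/z_2\ne0,1$ and $s\ge3$, and let $p$ be large. Define $\iota_j:\mathbb F_p\to\mathbb F_p$ by $\iota_j(0)=0$ and $\iota_j(n)=n^{-j}$ for $n\ne0$. For $y\in\{z,1/z\}$ put
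$$\phi_j^y(n)=\frac1{1-y}\sum_{i=0}^{p-1}y^i\,\iota_j(n-i).$$
Since $y^p=y$ in $\mathbb F_p$,
$$\phi^y_j(n)-y\,\phi^y_j(n-1)=\iota_j(n)\qquad\text{for all }n\in\mathbb F_p.\tag{12}$$

Let $t=\lfloor s/3\rfloor$, and take
$$U=\{(1),(3),\dots,(2t-1)\},\qquad I=U\cup\{\varnothing\},\qquad J=\{\varnothing,(1),(2),\dots,(t)\}.$$
Put $f_\varnothing=g_\varnothing=1$, $f_{(j)}=\phi^z_j$ and $g_{(l)}=\phi_l^{1/z}$. By (12), these are systems with multipliers $z$ and $1/z$. Clearly $u^+\notin I$ for $u\in U$, and $|I|\le3|U|$.

**Lemma 9.** *The moments have height at most $h=2+2\log s+\log\operatorname{ht}z$ over $1,\mathcal L_1(z),\dots,\mathcal L_s(z)$.*

*Proof.* Let $L\geq s$ be large and let $p>L+1$. In this proof, unlabelled sums run over $n\in\mathbb F_p$, and $\mathcal L_k$ denotes its $p$-component. Polynomials have $p$-integral coefficients and degree at most $L$. All subscripts on $\iota$, $\phi$ and $\mathcal L$ are at most $s$.

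*Moments with $u=\varnothing$ or $v=\varnothing$.* By the usual power sums,
$$\sum P=0,\qquad\sum P\,\iota_j=-(\partial^jP)(0).\tag{13}$$
Put $\nabla P=P(x+1)-P(x)$ and
$$T_y=\sum_{i\ge0}\frac{y^i}{(1-y)^{i+1}}\nabla^i .$$
Then $Q=T_yP$ satisfies $Q(x)-yQ(x+1)=P(x)$. Summation by parts and (12) give
$$\sum P\,\phi_j^y=\sum(T_yP)\,\iota_j=-(\partial^jT_yP)(0).\tag{14}$$

*Where the polylogarithms appear.* By partial fractions, $\sum_{n\ne0,1}n^{-k}(n-1)^{-j}$ is congruent to an integer $\gamma_{jk}$ independent of $p$. Rescaling $n$ gives
$$\sum\iota_k(n)\,\iota_j(n-i)=\gamma_{jk}\,\iota_{j+k}(i)$$
for $i\neq0$. For $i=0$, both sides vanish. From this and the definition of $\phi^y_j$,
$$\sum\iota_k\,\phi^y_j=\frac{\gamma_{jk}}{1-y}\,\mathcal L_{j+k}(y),\qquad\phi^y_j(0)=\frac{(-1)^j}{1-y}\,\mathcal L_j(y).\tag{15}$$
The substitution $n\mapsto p-n$ shows that $\mathcal L_k(1/z)=(-1)^kz^{-1}\mathcal L_k(z)$.

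*The remaining moments.* Put $G=\phi^z_j\phi_l^{1/z}$. By (12),
$$G(n-1)=\big(\phi^z_j(n)-\iota_j(n)\big)\big(\phi^{1/z}_l(n)-\iota_l(n)\big).$$
If $\deg P<L$ and $Q$ is the summation of $P$, summation by parts gives
$$\sum P\,G=-\sum Q\,\big(\iota_l\phi_j^z+\iota_j\phi_l^{1/z}-\iota_{j+l}\big).$$
The last term is evaluated by (13). For the other two, (11) gives
$$\sum Q\,\iota_k\phi_j^y=\sum_{i=0}^{k-1}(\partial^iQ)(0)\sum\iota_{k-i}\phi^y_j+\sum(\partial^kQ)\,\phi_j^y-(\partial^kQ)(0)\,\phi^y_j(0).$$
The right side is evaluated by (14) and (15).

So every moment is a combination of $1,\mathcal L_1(z),\dots,\mathcal L_s(z)$, with rational coefficients independent of $p$. There are $O_s(1)$ terms. Up to a fixed rational factor, each comes from $P$ or $Q$ by applying at most two operators $\partial^k$ with $k\le s$ and at most one $T_y$, and evaluating at $0$.

*Heights.* Let $Q$ be integer-valued of degree at most $L$. By (11), the coefficients of $\partial^kQ$ in the binomial basis are integer combinations of fractions $1/(l_1\cdots l_k)$ with $L\ge l_1>\dots>l_k\ge1$. For $k\le s$, their denominators therefore divide $E=\gcd(\ell_L^s,L!)$. By the prime number theorem,
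$$\log E\le\sum_{q\le L/s}s\log L+\sum_{L/s<q\le L}\frac{L\log q}{q-1}=(1+\log s)L+o(L),$$
where $q$ runs over primes.

In degree at most $L$, the operator $(z_2-z_1)^{L+1}T_y$ preserves integer-valuedness and has norm at most $(L+1)(\operatorname{ht}z)^{L+1}$. We may thus take $d_L$ to be a fixed integer multiple of $E^2|z_2-z_1|^{L+1}$. The resulting integer coefficients are at most $E^2(\operatorname{ht}z)^{L}e^{o(L)}\|P\|$ in absolute value. ∎

### 6.2. Proof of Theorem 3

Put $\sigma=\delta t/(h+2)$, with $h$ as in Lemma 9. By (5),
$$D\ge\min\{\sigma/24,\sqrt{\sigma/72}\}.$$
If $\sigma\ge1$, this gives $D\ge\sqrt\sigma/24$. If $\sigma<1$, the same bound follows from $D\ge1$. Finally, $\sigma\gg\delta s/\log(s\operatorname{ht}z)$ with an absolute constant. ∎

### 6.3. Proof of Corollary 4

We use the classical congruence
$$\mathcal L_k(-1)=(2^{2-k}-2)\,Z(k)\qquad(k\ge2),\tag{16}$$
see [SS2, Lemma 4.1]. Both sides vanish for even $k$.

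Let $D'\geq1$ be the dimension in part 1. By (16), the dimension in Theorem 3 for $z=-1$ is at most $D'+1\le2D'$. This proves part 1.

For part 2, take $\mathcal S$ to be the set of primes in question, which we may assume has positive upper density. Then $D'=1$, so part 1 gives $\delta\ll(\log s)/s$.

For part 3, call $k$ *exceptional* if the primes with $p\nmid B_{p-k}$ have density zero. There is a set $\mathcal S$ of density one on which $Z(k)$ vanishes for all exceptional $k\le s$. For this set, $D'-1$ is at most the number of non-exceptional $k\le s$. Part 1 gives the stated count.

Finally, Sakugawa and Seki prove the following [SS1, §5, proof of Corollary 3.5]. Suppose that $k$ is odd, $1<k<p-1$, and the $p$-component of $\mathcal L_k(-1)$ is non-zero. Then the mod $p$ étale polylogarithm at $-1$ is non-zero in $H^1(\mathbb Q_p(\mu_p),\mathbb F_p(k))$, and the restriction map in part 3 is an isomorphism. By (16), the hypothesis holds for fixed $k$ and all large $p$ with $p\nmid B_{p-k}$. ∎
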